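\documentclass[12pt]{amsproc}
\usepackage{amsmath,amssymb}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cC}{{\mathcal C}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\pt}[1]{\bigskip\noindent{\bf #1}}
\newcommand{\pf}{\bigskip\noindent{\bf {\em Proof.}} }

\begin{document}

\title[Lipschitz Functions and Noise Stability]{Lipschitz Functions of Semicircular Systems and Noise Stability for Pairs of Faces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the distributions of the self-adjoint $1$-Lipschitz functions of a semicircular system are exactly the images of the semicircle law under increasing contractions. We also determine, up to a universal factor, the least noise sensitivity of a projection of given trace for a bi-free Gaussian pair of faces, and we prove a sharp Harnack inequality between the two faces. No constant depends on the number of variables. The main tool is a determinant formula for the commutators of left variables with right creation operators.
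\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}
\label{sec0}

Semicircular systems act on the full Fock space both from the left and from the right. Voiculescu \cite{V3} showed that the two actions together give the Gaussian variables of a two-faced probability theory. One may then ask how much of the geometry of Gaussian measure these variables possess. Classically, that geometry is described by two theorems. The first is the isoperimetric theorem of Sudakov--Tsirelson and Borell (\cite{ST}, \cite{Bo1}). In an equivalent form, it says that the distribution of a $1$-Lipschitz function of a Gaussian vector is the image of the one-dimensional Gaussian law under an increasing contraction. The second is Borell's theorem \cite{Bo2} that half-spaces are the sets least sensitive to noise.

We prove the exact free analogue of the first theorem. If $u$ is a self-adjoint function of a semicircular system and its free difference quotient gradient is bounded by $L$, then $u$ is distributed like $f(s)$, with $s$ a single semicircular variable and $f$ increasing and $L$-Lipschitz. This is a sharp pointwise lower bound for the spectral density of every self-adjoint polynomial in semicircular variables. It extends to multi-matrix models with convex potential, as the classical theorem does in the L\'evy--Gromov inequality of Bakry and Ledoux \cite{BL}.

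We prove the analogue of the second theorem up to a universal factor, for all traces and all positive correlations. Let $p$ be a projection of trace $\delta\le 1/2$, and let the two faces have correlation $e^{-t}$, where $t\le\delta^{1/3}$. The probability that $p$ occurs in the left face and fails in the right face is then at least a constant times
\[
t\,\delta^{2/3}\bigl(1+\log(\delta^{1/3}/t)\bigr),
\]
and half-spaces attain this order. The logarithm has no counterpart for classical Gaussians. We obtain the sharp constants in two limits: $t\to0$ for polynomial threshold projections, and $\delta\to0$ for arbitrary projections. Whether half-spaces are exactly optimal for given $t$ and $\delta$ is left open.

Free versions of several other Gaussian inequalities have long been known, among them hypercontractivity and ultracontractivity (\cite{Bi}, \cite{Bz}) and the transportation inequality \cite{BV}. Recently Shlyakhtenko \cite{Sh} proved a one-variable free analogue of Bobkov's isoperimetric inequality. It concerns the $L^1$-norm of the difference quotient, which leads to a different perimeter from the one appearing here. Guionnet and Shlyakhtenko \cite{GS} showed that self-adjoint polynomials have connected spectrum in the semicircular and convex cases, and our first theorem is a sharp quantitative form of that fact. The regularity results of \cite{SS} and \cite{CS} control how much mass a polynomial can put in a small interval. We bound this mass from below.

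The proofs use the commutators of left variables with right creation operators. These operators form a dual system in the sense of \cite{V2}, and Miyagawa \cite{Mi} related the commutators to Hankel matrices in order to characterize rational functions. The idea of comparing two representations which differ by small operators comes from Connes' proof that the reduced $C^*$-algebra of a free group has no non-trivial projections \cite{Co}. In place of an index we compute a determinant, in the spirit of the Birman--Krein formula \cite{BK}. Its argument is the quantity $\tau(h-\sin h)$, and this is how the isoperimetric profile of the $3$-sphere enters.

There are eight sections after this introduction. Section~\ref{sec1} contains preliminaries. The determinant is computed in Section~\ref{sec2}, and in Section~\ref{sec3} we deduce from it a sharp inequality for unitary elements.

The distributions of Lipschitz elements are characterized in Section~\ref{sec4}. Section~\ref{sec5} applies this to free convolution and to convex potentials.

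Section~\ref{sec6} deals with noise sensitivity and Section~\ref{sec7} with the Harnack inequality. In Section~\ref{sec8} we explain why matrix coefficients cannot be allowed and state the remaining question.

\section{Preliminaries on Left and Right Operators on the Full Fock Space}
\label{sec1}

\noindent
{\bf 1.1.} Let $n\ge1$ and let $\cT$ be the full Fock space over ${\mathbb C}^n$. It has an orthonormal basis $(e_w)$ indexed by the words in $1,\dots,n$. We write $|w|$ for the length of $w$ and $\bar w$ for the reversed word. The vacuum is $\Omega=e_\emptyset$, and $P$ is the projection onto ${\mathbb C}\Omega$. The left and right creation operators are $l_ie_w=e_{iw}$ and $r_ie_w=e_{wi}$, and $l_{i_1\dots i_k}=l_{i_1}\cdots l_{i_k}$.

The operators $s_i=l_i+l_i^*$ are free, and each has the semicircle distribution $\sigma$ on $[-2,2]$. They generate a von~Neumann algebra $M$ on which $\tau=\langle\,\cdot\,\Omega,\Omega\rangle$ is a faithful trace \cite{V1}. A {\em polynomial} will be an element of the unital algebra generated by the $s_i$. For $x\in M$ we put
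\[
\|x\|_2=\|x\Omega\|,\qquad x_w=\langle x\Omega,e_w\rangle .
\]
The Hilbert--Schmidt and trace norms of operators on $\cT$ are $\|\cdot\|_{\HS}$ and $\|\cdot\|_1$.

\pt{1.2.} We shall use the following standard facts (\cite{BKS}, \cite{Bz}). The Wick polynomials
\begin{equation}
\label{wick}
W(w)=\sum_{w=v\bar v'}l_vl_{v'}^*
\end{equation}
form a basis of the polynomials, with $W(w)\Omega=e_w$ and $W(w)^*=W(\bar w)$. In particular $W(1^k)=U_k(s_1)$, where $U_k(2\cos\alpha)=\sin((k+1)\alpha)/\sin\alpha$. The homogeneous components $x_{[k]}=\sum_{|w|=k}x_wW(w)$ of $x\in M$ satisfy
\begin{equation}
\label{boz}
\|x_{[k]}\|\le(k+1)\|x_{[k]}\|_2 .
\end{equation}
For $0<\rho<1$, the free Ornstein--Uhlenbeck operator $T_\rho x=\sum_k\rho^kx_{[k]}$ is unital, completely positive and trace-preserving.

\pt{1.3.} The operator $T_\rho$ describes a Gaussian pair of faces. Consider the full Fock space over a space with orthonormal basis $e_i,e_i'$ $(1\le i\le n)$, and put $f_i=\rho e_i+(1-\rho^2)^{1/2}e_i'$. The left variables $l(e_i)+l^*(e_i)$ commute with the right variables $r(f_i)+r^*(f_i)$. By \cite[Theorem~7.8]{V3}, together they have the hermitian bi-free central limit distribution with covariance $\left(\begin{smallmatrix}1&\rho\\ \rho&1\end{smallmatrix}\right)\otimes I_n$.

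We identify $M$ with the algebra of the left variables. For $y\in M$, let $y^{(\rho)}$ be its image under the trace-preserving embedding $s_i\mapsto l(f_i)+l^*(f_i)$, and let $y^R$ be right multiplication by $y^{(\rho)}$. The operators $y^R$ form the right face. If $\varphi_\rho$ is the vacuum state, then
\[
\varphi_\rho(x\,y^R)=\tau(x\,T_\rho y),\qquad x,y\in M .
\]

\pt{1.4.} The formula $\pi(x)=\sum_ir_ixr_i^*$ defines a normal $*$-endomorphism of ${\mathcal B}(\cT)$, with $\pi(1)=1-P$. For $x\in M$ we define
\[
H(x)=x-\pi(x),\qquad D_i(x)=[x,r_i]=H(x)r_i .
\]

\pt{1.5. Lemma.} {\em If $x\in M$, then
\[
\langle H(x)e_v,e_w\rangle=x_{w\bar v},\qquad \langle D_i(x)e_v,e_w\rangle=x_{wi\bar v}.
\]}

\pf The operator $l_wl_v^*$ sends $e_{vc}$ to $e_{wc}$ for every word $c$, and it annihilates the other basis vectors. The operator $\pi(l_wl_v^*)$ has the same description with $c$ required to be non-empty. So their difference is the matrix unit sending $e_v$ to $e_w$. By \eqref{wick}, the first formula holds for polynomials, and it extends to $M$ by normality. The second formula follows from the first. \qed

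\pt{1.6.} The lemma shows that $H(x)$ has finite rank if $x$ is a polynomial, that $D_i(s_j)=\delta_{ij}P$, and that $D_i(x)^*=D_i(x^*)$. It also gives
\begin{equation}
\label{energy}
\begin{aligned}
\cE(x)&:=\sum_kk\|x_{[k]}\|_2^2=\sum_i\|D_i(x)\|_{\HS}^2,\\
\|H(x)\|_{\HS}^2&=\cE(x)+\|x\|_2^2 .
\end{aligned}
\end{equation}
Let $\cD=\{x\in M\mid\cE(x)<\infty\}$. Since the $D_i$ are derivations, $\cD$ is a $*$-algebra.

For each $x\in\cD$ there is a norm-bounded sequence of polynomials $x_m$, self-adjoint if $x$ is, with $\|H(x_m-x)\|_{\HS}\to0$. Indeed, we may first replace $x$ by $T_\rho x$ with $\rho$ close to $1$, and then truncate the series for $T_\rho x$, which converges in norm by \eqref{boz}. Such a sequence converges to $x$ strongly.

\pt{1.7.} Let $u=u^*\in\cD$. Left and right multiplication by $u$ are commuting self-adjoint operators on the Hilbert--Schmidt class. Hence there is a finite symmetric measure $\kappa_u$ on ${\mathbb R}^2$ such that
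\[
\kappa_u(A\times B)=\sum_i\|1_A(u)D_i(u)1_B(u)\|_{\HS}^2 .
\]
Write $f^{[1]}(x,y)=(f(x)-f(y))/(x-y)$, with the value $f'(x)$ on the diagonal. If $f$ is of class $C^1$, then $f(u)\in\cD$ and
\begin{equation}
\label{chain}
\cE(f(u))=\iint|f^{[1]}|^2\,d\kappa_u .
\end{equation}
This is the Leibniz rule when $f$ is a polynomial, and it follows in general by approximation in $C^1$.

\section{A Trace Formula and a Determinant}
\label{sec2}

\noindent
{\bf 2.1. Lemma.} {\em If $x,y,z\in\cD$, then
\[
\Tr\bigl(H(x)H(y)H(z)\bigr)=\tau(xyz).
\]}

\pf Take first $x=W(w_1)$, $y=W(w_2)$, $z=W(w_3)$. By Lemma~1.5, the left-hand side is the number of triples of words $(a,b,c)$ with
\[
w_1=a\bar b,\qquad w_2=b\bar c,\qquad w_3=c\bar a .
\]
By \eqref{wick}, the right-hand side is $\sum_{w_2=b\bar c}\langle l_bl_c^*e_{w_3},e_{\bar w_1}\rangle$. A term of this sum equals $1$ if $w_3=c\bar a$ and $\bar w_1=b\bar a$ for some word $a$, and it is $0$ otherwise. So the formula holds for polynomials.

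When two of the variables are fixed in $\cD$, both sides are continuous in the third for the norm $\|H(\cdot)\|_{\HS}\ge\|\cdot\|_2$. By 1.6 the formula extends to $\cD$, one variable at a time. \qed

\pt{2.2.} For $h=h^*\in\cD$ consider the unitary operators
\[
\Sigma_t(h)=e^{ith}e^{-it\pi(h)},\qquad \Sigma(h)=\Sigma_1(h).
\]
Differentiating in $t$ gives
\begin{equation}
\label{duh}
\Sigma_t(h)-1=i\int_0^te^{ish}H(h)e^{-is\pi(h)}\,ds ,
\end{equation}
so $\Sigma_t(h)-1$ is Hilbert--Schmidt. Since $\pi$ is a homomorphism, we also have
\begin{equation}
\label{diff}
e^{ith}-e^{it\pi(h)}=H(e^{ith}-1).
\end{equation}

If $\Sigma-1$ is Hilbert--Schmidt and $\Sigma$ has eigenvalues $\lambda_j$, its regularized determinant is $\det_2\Sigma=\prod_j\lambda_je^{1-\lambda_j}$. It is continuous for the Hilbert--Schmidt norm, and it equals $\det\Sigma\cdot e^{-\Tr(\Sigma-1)}$ when $\Sigma-1$ is of trace class \cite[Chapter~9]{Si}.

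\pt{2.3. Theorem.} {\em If $h=h^*\in\cD$, then
\[
{\det}_2\,\Sigma(h)=\exp\Bigl(\tfrac12\|\Sigma(h)-1\|_{\HS}^2+i\,\tau(h-\sin h)\Bigr).
\]}

\pf If $h_m\to h$ as in 1.6, then $\|\Sigma(h_m)-\Sigma(h)\|_{\HS}\to0$ by \eqref{duh}. So we may assume that $h$ is a polynomial. Then $H(h)$ has finite rank, and $\Sigma_t-1=\Sigma_t(h)-1$ is a $C^1$ function of $t$ with values in the trace class. Since $\Tr(\Sigma_t^{-1}\Sigma_t')=i\Tr H(h)$, we get
\[
\det\Sigma_1=\exp(i\Tr H(h)).
\]

Put $U=e^{it\pi(h)}$ and $V=e^{ith}$. For any two unitaries,
\[
\Re(U^*V)=1-\tfrac12(V-U)^*(V-U).
\]
Using \eqref{duh}, \eqref{diff} and Lemma~2.1, we find
\[
\begin{aligned}
\frac{d}{dt}\Im\Tr(\Sigma_t-1)&=\Tr\bigl(H(h)\Re(U^*V)\bigr)\\
&=\Tr H(h)-\tfrac12\Tr\bigl(H(h)H(e^{-ith}-1)H(e^{ith}-1)\bigr)\\
&=\Tr H(h)-\tau(h-h\cos th).
\end{aligned}
\]
Therefore $\Im\Tr(\Sigma_1-1)=\Tr H(h)-\tau(h-\sin h)$. Since $\Sigma_1$ is unitary, $\Re\Tr(\Sigma_1-1)=-\frac12\|\Sigma_1-1\|_{\HS}^2$. The two terms $\Tr H(h)$ cancel in $\det\Sigma_1\cdot e^{-\Tr(\Sigma_1-1)}$, and the formula follows. \qed

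\section{The Isoperimetric Inequality for Unitaries}
\label{sec3}

\noindent
{\bf 3.1. Definition.} Let $\omega(\theta)=(\theta-\sin\theta\cos\theta)/\pi$, an increasing homeomorphism of ${\mathbb R}$. The {\em profile} $J:{\mathbb R}\to[0,1]$ is defined by
\[
J(\omega(\theta))=\sin^2\theta .
\]

\bigskip
For $0\le\theta\le\pi$ we have $\omega(\theta)=\sigma([2\cos\theta,2])$, and the density of $\sigma$ at $2\cos\theta$ is $\pi^{-1}\sin\theta$. Thus $\pi^{-1}J(\delta)^{1/2}$ is the density of $\sigma$ at its $\delta$-quantile. Up to normalization, $\omega(\theta)$ and $\sin^2\theta$ are also the volume and the boundary area of a ball of radius $\theta$ in the $3$-sphere.

The function $J$ is continuous, even and $1$-periodic, with $J(0)=0$. On $(0,1)$ we have $J'(\omega(\theta))=\pi\cot\theta$, so $J$ is increasing and concave on $[0,1/2]$. Since $J(a)=J(\operatorname{dist}(a,{\mathbb Z}))$, it follows that
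\begin{equation}
\label{subadd}
J(a+b)\le J(a)+J(b),\qquad a,b\in{\mathbb R}.
\end{equation}

\pt{3.2. Theorem.} {\em If $h=h^*\in\cD$, then
\[
4J\Bigl(\frac{\tau(h-\sin h)}{2\pi}\Bigr)\le\cE(e^{ih})+\|e^{ih}-1\|_2^2 .
\]}

\pf Let $e^{2i\theta_j}$, with $|\theta_j|\le\pi/2$, be the eigenvalues of $\Sigma(h)$. By \eqref{energy} and \eqref{diff},
\[
\sum_j4\sin^2\theta_j=\|\Sigma(h)-1\|_{\HS}^2=\cE(e^{ih})+\|e^{ih}-1\|_2^2 .
\]
The argument of $\det_2\Sigma(h)$ is the absolutely convergent sum $\sum_j(2\theta_j-\sin2\theta_j)$. So Theorem~2.3 gives
\[
\sum_j\omega(\theta_j)\equiv\frac{\tau(h-\sin h)}{2\pi}\pmod 1 .
\]
Now apply $J$ and use \eqref{subadd}. \qed

\pt{3.3. Remark.} Equality holds whenever $H(e^{ih}-1)$ has rank at most one. This is so if $h$ is a scalar. It is also so if $e^{ih}=(s_1-\bar z)(s_1-z)^{-1}$ with $\Im z>0$, because $(z-s_1)^{-1}=\sum_k\zeta^{k+1}U_k(s_1)$ when $z=\zeta+\zeta^{-1}$ and $|\zeta|<1$.

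Taking $h=\varepsilon x$ with $x\ge0$ and letting $\varepsilon\to0$ gives $\tau(x^3)^{2/3}\le\cE(x)+\|x\|_2^2$, which can also be read off from Lemma~2.1. For $n=1$ this is the sharp $H^{1/2}$ Sobolev inequality for zonal functions on the $3$-sphere \cite{Be}.

\section{The Distributions of Lipschitz Elements}
\label{sec4}

\noindent
{\bf 4.1. Definition.} For $u\in M$, let $\Lip(u)$ be the least $L\in[0,\infty]$ such that
\[
\sum_i\|aD_i(u)b\|_{\HS}^2\le L^2\|a\|_2^2\|b\|_2^2\qquad\text{for all $a,b\in M$.}
\]

\bigskip
Clearly $\Lip(u)<\infty$ implies $u\in\cD$, and $\Lip$ is lower semicontinuous for the operator norm.

The map $a\otimes b\mapsto aPb$ extends to a unitary from $L^2(M\bar\otimes M^{op})$ onto the Hilbert--Schmidt class. If $u$ is a polynomial, this map sends the free difference quotient $\partial_iu$ of \cite{V2} to $D_i(u)$, since both are derivations and they correspond on the generators. It follows that
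\begin{equation}
\label{lip}
\Lip(u)^2\le\Bigl\|\sum_i(\partial_iu)(\partial_iu)^*\Bigr\|_{M\bar\otimes M^{op}} .
\end{equation}
So $\Lip(u)$ is at most the uniform norm of the free gradient.

\pt{4.2. Theorem.} {\em Let $\mu$ be a compactly supported probability measure on ${\mathbb R}$, with distribution function $F$, and let $L>0$. The following are equivalent.
\begin{itemize}
\item[{\rm (i)}] For some $n$, the measure $\mu$ is the distribution of a self-adjoint $u\in M$ with $\Lip(u)\le L$.
\item[{\rm (ii)}] For Lebesgue almost every $E\in{\mathbb R}$,
\[
F'(E)\ge\frac{J(F(E))^{1/2}}{\pi L}.
\]
\item[{\rm (iii)}] $\mu$ is the image of $\sigma$ under a non-decreasing $L$-Lipschitz map $f:[-2,2]\to{\mathbb R}$.
\end{itemize}}

\pf (i) $\Rightarrow$ (ii). Let $z=E+i\eta$ with $\eta>0$, and let $R=(u-z)^{-1}$. Let $h_z=2\arg(u-\bar z)$, the argument being taken in $(0,\pi)$. Then $h_z\in\cD$ and $e^{ih_z}=1+2i\eta R$. Put
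\[
\gamma(z)=\eta\|R\|_2^2=\int\frac{\eta\,d\mu(x)}{(x-E)^2+\eta^2}.
\]
Since $D_i(R)=-RD_i(u)R$, we have
\[
\begin{aligned}
\cE(e^{ih_z})&=4\eta^2\sum_i\|RD_i(u)R\|_{\HS}^2\le4L^2\gamma(z)^2,\\
\|e^{ih_z}-1\|_2^2&=4\eta\gamma(z).
\end{aligned}
\]
Suppose that $E$ is not an atom of $\mu$, and let $\eta\to0$. By dominated convergence, $\tau(h_z)\to2\pi F(E)$, $\tau(\sin h_z)\to0$ and $\eta\gamma(z)\to0$. So Theorem~3.2 gives
\begin{equation}
\label{flux}
4J(F(E))\le\liminf_{\eta\to0}\cE(e^{ih_z}).
\end{equation}
By Fatou's theorem on Poisson integrals, $\gamma(z)\to\pi F'(E)$ for almost every $E$. This proves (ii).

(ii) $\Rightarrow$ (iii). Let $F_\sigma$ be the distribution function of $\sigma$, and let $I$ be the interior of the convex hull of the support of $\mu$. On $I$ we have $0<F<1$, and $\psi=F_\sigma^{-1}\circ F$ is non-decreasing. Almost everywhere on $I$,
\[
\psi'=\pi F'\,J(F)^{-1/2}\ge1/L .
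\]
Hence $\psi(b)-\psi(a)\ge(b-a)/L$ whenever $a<b$ are in $I$.

For $-2<y<2$ put $f(y)=\inf\{a\mid F(a)\ge F_\sigma(y)\}$. This function is non-decreasing and maps $\sigma$ to $\mu$. If $f(y)<a<b<f(y')$, then $a,b\in I$ and $y\le\psi(a)\le\psi(b)\le y'$. Thus $b-a\le L(y'-y)$. So $f$ is $L$-Lipschitz, and it extends to $[-2,2]$.

(iii) $\Rightarrow$ (i). Take $u=f(s_1)$. If $f$ is a polynomial, then $\partial_1u=f^{[1]}(s_1\otimes1,1\otimes s_1)$ and the other $\partial_iu$ vanish, so $\Lip(u)\le L$ by \eqref{lip}. In general $f$ is a uniform limit of polynomials which are $L$-Lipschitz on $[-2,2]$, and we use lower semicontinuity. \qed

\pt{4.3. Corollary.} {\em Let $u=u^*\in M$ have distribution function $F$, and suppose that $\Lip(u)\le L$, where $0<L<\infty$.}

a) {\em If $F(a)=F_\sigma(y)$ with $-2<y<2$, then $F(a+r)\ge F_\sigma(y+r/L)$ for all $r\ge0$.}

b) {\em The spectrum of $u$ is an interval contained in $[\tau(u)-2L,\tau(u)+2L]$. On each compact subset of its interior, $F'$ is essentially bounded away from $0$.}

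\pf Let $f$ be as in (iii). In a) we have $f(y)\le a$. Hence $f\le a+r$ at all points of $[-2,2]$ not exceeding $y+r/L$. In b) the spectrum is $f([-2,2])$, and
\[
f(2)-\tau(u)\le L\int(2-y)\,d\sigma(y)=2L .
\]
The other end is treated in the same way. The last assertion follows from (ii). \qed

\bigskip
The bounds in (ii), a) and b) are attained by $u=Ls_1$.

\section{Free Convolution and Convex Potentials}
\label{sec5}

\noindent
{\bf 5.1.} Let $\cC_L$ denote the class of measures described in Theorem~4.2. By (iii) and the Arzel\`a--Ascoli theorem, $\cC_L$ is closed under weak limits of probability measures.

\pt{5.2. Corollary.} {\em If $\mu\in\cC_a$ and $\nu\in\cC_b$, then $\mu\boxplus\nu\in\cC_{\sqrt{a^2+b^2}}$.}

\pf Let $f$ and $g$ be the maps given by (iii). Then $u=f(s_1)+g(s_2)$ has distribution $\mu\boxplus\nu$. Since $D_1(u)=D_1(f(s_1))$ and $D_2(u)=D_2(g(s_2))$, we have $\Lip(u)^2\le a^2+b^2$. \qed

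\pt{5.3.} Let $B_1,\dots,B_n$ be self-adjoint non-commutative polynomials in $n$ indeterminates, and let $c,K>0$. By a {\em $K$-tuple} we mean a self-adjoint $n$-tuple $Y$ in a tracial von~Neumann algebra $N$, with $\|Y_i\|\le K$ for all $i$. We make two assumptions.
\begin{itemize}
\item[(A)] For every $K$-tuple $Y$, the matrix $A(Y)=(\partial_jB_i(Y))_{i,j}$ over $N\bar\otimes N^{op}$ satisfies $\Re A(Y)\ge c$.
\item[(B)] If $S$ is an $n$-dimensional free Brownian motion, the solution of
\[
X(t)=S(t)-\frac12\int_0^tB(X(r))\,dr
\]
exists for all $t\ge0$, and $\sup_{t,i}\|X_i(t)\|<K$.
\end{itemize}
When $B$ is the cyclic gradient of a potential $V$, condition (A) is a lower bound on the Hessian of $V$. For the locally strictly convex potentials of \cite{GS}, it is shown there that $X(t)$ stays bounded and converges in distribution to the large $N$ limit of the matrix model. Both assumptions hold, for instance, for small perturbations of $V=\frac12\sum_iX_i^2$.

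\pt{5.4. Theorem.} {\em Assume {\rm (A)} and {\rm (B)}. Let $Q$ be a self-adjoint non-commutative polynomial, and let $L>0$ be such that
\[
\Bigl\|\sum_i\partial_iQ(Y)\,\partial_iQ(Y)^*\Bigr\|\le L^2\qquad\text{for all $K$-tuples $Y$.}
\]
Then the distributions of the $Q(X(t))$, and all their limits as $t\to\infty$, belong to $\cC_{L/\sqrt c}$.}

\pf Fix $t>0$ and let $\varepsilon=t/m$. Consider the Euler scheme
\[
Y^0=0,\qquad Y^{k+1}=Y^k-\tfrac\varepsilon2B(Y^k)+\varepsilon^{1/2}s^{(k)},\qquad 0\le k<m,
\]
where $s^{(k)}=\varepsilon^{-1/2}(S((k+1)\varepsilon)-S(k\varepsilon))$. The components of the $s^{(k)}$ form a semicircular system of $mn$ elements, and the $Y^k_i$ are polynomials in them. The path $S$ is norm-continuous and $B$ is Lipschitz on bounded sets. So Gronwall's lemma gives $\max_k\|Y^k-X(k\varepsilon)\|\to0$ as $m\to\infty$. In particular the $Y^k$ are $K$-tuples when $m$ is large.

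Let $G^k$ be the rectangular matrix of free difference quotients of $Y^k$ with respect to $s^{(0)},\dots,s^{(k-1)}$. The chain rule gives the block row
\[
G^{k+1}=\bigl(\,(1-\tfrac\varepsilon2A(Y^k))G^k,\ \ \varepsilon^{1/2}I_n\,\bigr).
\]
By (A), $\|1-\frac\varepsilon2A(Y^k)\|^2\le1-c\varepsilon+C\varepsilon^2$, where $C$ depends only on $B$ and $K$. Hence
\[
\|G^{k+1}\|^2\le(1-c\varepsilon+C\varepsilon^2)\|G^k\|^2+\varepsilon ,
\]
and by induction $\|G^m\|^2\le(c-C\varepsilon)^{-1}$ for small $\varepsilon$. The chain rule and \eqref{lip} now give $\Lip(Q(Y^m))\le L(c-C\varepsilon)^{-1/2}$. Theorem~4.2 applies with no loss from the growing number of variables. We conclude by letting $m\to\infty$ and using 5.1. \qed

\section{Noise Sensitivity for Gaussian Pairs of Faces}
\label{sec6}

\noindent
{\bf 6.1. Definition.} Let $p\in M$ be a projection, let $t>0$ and put $\rho=e^{-t}$. With the notation of 1.3, the {\em noise sensitivity} of $p$ is
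\[
\NS_t(p)=\varphi_\rho\bigl(p\,(1-p)^R\bigr)=\sum_k(1-e^{-tk})\|p_{[k]}\|_2^2 .
\]
The {\em half-space} of trace $\delta=\omega(\theta)$, $0\le\theta\le\pi$, is the projection $q_\delta=1_{[2\cos\theta,2]}(s_1)$.

\bigskip
We have $\NS_t(1-p)=\NS_t(p)$ and $\NS_t(q_{1-\delta})=\NS_t(q_\delta)$. So it suffices to consider $\delta=\omega(\theta)$ with $0<\theta\le\pi/2$. In this range $\delta$ is comparable to $\theta^3$ and $J(\delta)$ to $\theta^2$. In 6.3 and 6.4 the letters $c$, $c_1$ and $C$ denote positive universal constants, which may change from line to line.

\pt{6.2. Lemma.} {\em If $a,x\in M$ and $t>0$, then
\[
\sum_i\|aD_i(T_{e^{-t}}x)\|_{\HS}^2\le\frac{\|a\|_2^2\,\|x\|^2}{2t}.
\]}

\pf Put $\rho=e^{-t}$ and work in the Fock space of 1.3. The words with exactly one primed letter span a subspace which reduces $M$. We identify this subspace with $n$ copies of the Hilbert--Schmidt class, letting $e_w\otimes e_i'\otimes e_{\bar v}$ correspond to the matrix unit from $e_v$ to $e_w$ in the $i$-th copy. Then $M$ acts by left multiplication.

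By Lemma~1.5, the component of $x^{(\rho)}\Omega$ in this subspace is $(\rho^{-2}-1)^{1/2}(D_i(T_\rho x))_i$. Therefore
\[
(\rho^{-2}-1)\sum_i\|aD_i(T_\rho x)\|_{\HS}^2\le\|ax^{(\rho)}\Omega\|^2\le\|a\|_2^2\|x\|^2 .
\]
The last step uses that the vacuum state is a trace on the algebra generated by $a$ and $x^{(\rho)}$. Finally, $\rho^{-2}-1\ge2t$. \qed

\bigskip
The next lemma says that a projection loses a definite amount under smoothing at every scale.

\pt{6.3. Lemma.} {\em Let $p$ be a projection of trace $\delta=\omega(\theta)$, and let $0<t\le\theta\le\pi/2$. Then
\[
\|p-T_{e^{-t}}p\|_2^2\ge c\,t\theta^2 .
\]}

\pf Put $u=T_{e^{-t}}p$, $\alpha=\|p-u\|_2^2$ and $g(x)=x(1-x)$. Then $u\in\cD$, $0\le u\le1$ and $\tau(u)=\delta$. We have
\[
\begin{aligned}
g(u)&=(\tfrac12-u)(u-p)+(u-p)(\tfrac12-p),\\
\tau(g(u))&=2\tau(p(p-u))-\alpha ,
\end{aligned}
\]
and consequently
\begin{equation}
\label{g}
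\|g(u)\|_2^2\le\alpha,\qquad\tau(g(u))\le2(\delta\alpha)^{1/2}.
\end{equation}

Let $k(x)=2\pi x-\sin2\pi x$ and $f=e^{ik}$. The smooth functions $f-1$ and $k-\sin k-2\pi x$ vanish at $0$ and at $1$, so their absolute values are at most $Cg$ on $[0,1]$. Also $f'(0)=f'(1)=0$, so the smooth function $f^{[1]}$ vanishes at the four corners of $[0,1]^2$. Hence on this square
\[
|f^{[1]}(x,y)|\le C(g(x)+g(y)).
\]
From \eqref{chain}, the symmetry of $\kappa_u$, Lemma~6.2 and \eqref{g} we obtain
\[
\cE(f(u))+\|f(u)-1\|_2^2\le C\sum_i\|g(u)D_i(u)\|_{\HS}^2+C\alpha\le C\alpha/t .
\]

Now let $h=k(u)$ and $\delta'=\tau(h-\sin h)/2\pi$. By \eqref{g}, $|\delta'-\delta|\le C(\delta\alpha)^{1/2}$. So there is $c_1$ such that $\alpha\le c_1\delta$ implies $\delta/2\le\delta'\le3/4$, and then $J(\delta')\ge J(\delta/2)\ge J(\delta)/2$. In this case Theorem~3.2 gives $2J(\delta)\le C\alpha/t$, which is the assertion. In the opposite case $\alpha>c_1\delta\ge c\,\theta^3\ge c\,t\theta^2$. \qed

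\pt{6.4. Theorem.} {\em For $0<\theta\le\pi/2$ and $t>0$ put
\[
\Lambda(t,\theta)=\begin{cases}
t\theta^2\bigl(1+\log(\theta/t)\bigr)&\text{if $t\le\theta$,}\\
\theta^3&\text{if $t\ge\theta$.}
\end{cases}
\]
For every $n$ and every projection $p\in M$ of trace $\delta=\omega(\theta)$,
\[
\NS_t(p)\ge c\,\Lambda(t,\theta),\qquad\NS_t(q_\delta)\le C\Lambda(t,\theta).
\]
Thus half-spaces minimize noise sensitivity up to a universal factor, for all traces and all $t>0$.}

\pf Let $t\le\theta$. For every $k\ge0$,
\[
\int_t^\infty(1-e^{-sk})^2\,\frac{ds}{s^2}\le\min(2k,1/t)\le\frac4t(1-e^{-tk}).
\]
We multiply by $\|p_{[k]}\|_2^2$, sum over $k$ and apply Lemma~6.3. This gives
\[
\frac4t\NS_t(p)\ge\int_t^\theta\|p-T_{e^{-s}}p\|_2^2\,\frac{ds}{s^2}\ge c\,\theta^2\log(\theta/t).
\]
We also have $\NS_t(p)\ge\|p-T_{e^{-t}}p\|_2^2\ge c\,t\theta^2$. This proves the lower bound for $t\le\theta$. For $t\ge\theta$ it follows because $\NS_t(p)$ increases with $t$.

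For $k\ge1$ the coefficient of $U_k(s_1)$ in $q_\delta$ is
\[
a_k=\frac2\pi\int_0^\theta\sin((k+1)\alpha)\sin\alpha\,d\alpha=\frac1\pi\Bigl(\frac{\sin k\theta}k-\frac{\sin(k+2)\theta}{k+2}\Bigr).
\]
So $|a_k|\le2\theta/k$, and moreover $\sum_ka_k^2\le\delta$. The second bound settles the case $t\ge\theta$. For $t\le\theta$ we split $\sum_k\min(1,tk)a_k^2$ at $k=1/\theta$ and $k=1/t$, and find
\[
\NS_t(q_\delta)\le t\delta/\theta+4t\theta^2\bigl(1+\log(\theta/t)\bigr)+8t\theta^2\le C\Lambda(t,\theta).
\]
\qed

\bigskip
For spectral projections of polynomials we can identify the best constant as $t\to0$.

\pt{6.5. Theorem.} {\em Let $u$ be a non-constant self-adjoint polynomial. For Lebesgue almost every $E$, the projection $p=1_{(E,\infty)}(u)$ satisfies
\[
\lim_{t\to0}\frac{\NS_t(p)}{t\log(1/t)}\ge\frac2{\pi^2}J(\tau(p)),
\]
the limit existing. For half-spaces there is equality.}

\pf In this proof the constants may depend on $u$ and $E$. Let $d$ be the degree of $u$, and let $\Pi$ be the projection onto the span of the words of length less than $d$. Then $D_i(u)=\Pi D_i(u)\Pi$. Consider the matrix-valued measure $m(A)=\Pi1_A(u)\Pi$ and its trace $\nu$. The distribution of $u$ is dominated by $\nu$, and
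\[
\kappa_u(dx,dy)=\sum_i\Tr\bigl(m(dx)D_i(u)m(dy)D_i(u)\bigr)\le C\,\nu(dx)\nu(dy).
\]

Almost every $E$ is a Lebesgue point of $m$. This means that there is a matrix $m_E$ such that $m(dx)-m_E\,dx$ has total variation $o(r)$ on $[E-r,E+r]$. Fix such an $E$ and put
\[
\Phi=\sum_i\Tr\bigl(m_ED_i(u)m_ED_i(u)\bigr).
\]
Then $\nu([E-r,E+r])\le Cr$ for all $r>0$, and $\kappa_u-\Phi\,dx\,dy$ has total variation $o(r^2)$ on $[E-r,E+r]^2$.

With the notation of the proof of Theorem~4.2, we have $\eta\,\Pi R^*R\,\Pi\to\pi m_E$ as $\eta\to0$, and so $\cE(e^{ih_z})\to4\pi^2\Phi$. Thus \eqref{flux} gives $\Phi\ge\pi^{-2}J(\tau(p))$. If $u=s_1$, every $E\in(-2,2)$ is a Lebesgue point and $\Phi=F_\sigma'(E)^2=\pi^{-2}J(\tau(p))$. It remains to show that the limit in the statement is $2\Phi$.

An increasing affine change of $u$ does not affect $\Phi$, so we assume $E=0$ and $\|u\|\le1$. Let $\chi=1_{(0,\infty)}$. For an odd integer $N$, let $f_N$ be the polynomial with $f_N(-1)=0$ and $f_N(1)=1$ whose derivative is proportional to $(\sin(N\arcsin x)/x)^4$. Its degree is less than $4N$, and on $[-1,1]$
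\[
|f_N'(x)|\le CN(1+N|x|)^{-4},\qquad|f_N(x)-\chi(x)|\le C(1+N|x|)^{-3}.
\]
In particular $\|p-f_N(u)\|_2^2\le C/N$.

For $r=1,\frac12,\frac14,\dots$ let $A_r=\{r/2<\max(|x|,|y|)\le r\}$. If $r\ge1/N$, then on $A_r$
\[
|f_N^{[1]}-\chi^{[1]}|\le\frac Cr\bigl((1+N|x|)^{-3}+(1+N|y|)^{-3}\bigr).
\]
To see this, use the bound on $f_N-\chi$ when $|x-y|\ge r/4$, and the bound on $f_N'$ otherwise. The square of the right-hand side has $\kappa_u$-integral at most $C/(Nr)$ over $A_r$, and the sum of these bounds over $r\ge1/N$ is $O(1)$. The remaining central square contributes $O(1)$ to $\iint|f_N^{[1]}|^2d\kappa_u$. Finally, $|\chi^{[1]}|\le2/r$ on $A_r$, so as $r\to0$
\[
\iint_{A_r}|\chi^{[1]}|^2\,d\kappa_u\longrightarrow\Phi\iint_{A_1}|\chi^{[1]}|^2\,dx\,dy=2\Phi\log2 .
\]
By \eqref{chain} we conclude that $\cE(f_N(u))=(2\Phi+o(1))\log N$.

The polynomial $f_N(u)$ has degree less than $4dN$, and $\|p-f_N(u)\|_2^2\le C/N$. It follows that, as $K\to\infty$,
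\[
\sum_{k\le K}k\|p_{[k]}\|_2^2=(2\Phi+o(1))\log K,\qquad\sum_{k>K}\|p_{[k]}\|_2^2\le C/K .
\]
Summing the second estimate over dyadic blocks gives $\sum_{k\le K}k^2\|p_{[k]}\|_2^2\le CK$. Hence
\[
\NS_t(p)=t\sum_{k\le1/t}k\|p_{[k]}\|_2^2+O(t)=(2\Phi+o(1))\,t\log(1/t).
\]
\qed

\section{The Harnack Inequality}
\label{sec7}

\noindent
{\bf 7.1.} We turn to the correlation between two arbitrary positive elements, one in each face. The upper bound below can also be deduced from \eqref{boz}, and it is a form of the known ultracontractivity (\cite{Bi}, \cite{Bz}). Our main concern is the lower bound.

\pt{7.2. Theorem.} {\em Let $0<\rho<1$, and let $x,y\in M$ be positive with $\tau(x)=\tau(y)=1$. Then
\[
\frac{1-\rho}{(1+\rho)^3}\le\varphi_\rho(x\,y^R)\le\frac{1+\rho}{(1-\rho)^3}.
\]
Both constants are best possible, for every $n$.}

\pf By Kaplansky's density theorem we may assume that $x=aa^*$ and $y=bb^*$, with $a$ and $b$ polynomials. Let $Z=\langle\,\cdot\,,b\Omega\rangle a\Omega$, a rank one operator of norm $1$. Expanding $y$ in the basis $W(w)$ gives
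\[
\tau(xT_\rho y)=\sum_w\rho^{|w|}\langle W(w)ZW(w)^*,Z\rangle_{\HS}.
\]
On the Hilbert--Schmidt class define
\[
\Psi(X)=\sum_il_i^*Xl_i,\qquad \Gamma(X)=\sum_il_iXl_i .
\]
Then $\Gamma$ is a contraction, because $\|\Gamma(X)\|_{\HS}^2=\sum_i\|Xl_i\|_{\HS}^2\le\|X\|_{\HS}^2$. The map $\Psi$ is a contraction for the trace norm, being the predual of the $*$-homomorphism $X\mapsto\sum_il_iXl_i^*$.

Apply \eqref{wick} to both $W(w)$ and $W(w)^*$. This cuts $w$ at two places, so that $w=v_1v_2v_3$. If the cut belonging to $W(w)$ comes first, or if the cuts coincide, the corresponding term is
\[
l_{v_1}l_{\bar v_2}^*l_{\bar v_3}^*\,Z\,l_{\bar v_3}l_{v_2}^*l_{v_1}^* .
\]
Otherwise $v_2\ne\emptyset$ and the term is $l_{v_1}l_{v_2}l_{\bar v_3}^*Zl_{\bar v_3}l_{\bar v_2}l_{v_1}^*$. Summing over the words $v_1,v_2,v_3$ of lengths $k_1,k_2,k_3$ gives $\Psi^{*k_1}\Gamma^{*k_2}\Psi^{k_3}(Z)$ in the first case and $\Psi^{*k_1}\Gamma^{k_2}\Psi^{k_3}(Z)$ in the second. Only finitely many of these have a non-zero inner product with $Z$. Therefore
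\[
\tau(xT_\rho y)=\langle{\mathcal P}Z',Z'\rangle_{\HS},
\]
where
\[
Z'=\sum_{k\ge0}\rho^k\Psi^k(Z),\qquad{\mathcal P}=1+\sum_{k\ge1}\rho^k(\Gamma^k+\Gamma^{*k}).
\]
A unitary dilation of $\Gamma$ and the bounds for the Poisson kernel of the disk give
\[
\frac{1-\rho}{1+\rho}\le{\mathcal P}\le\frac{1+\rho}{1-\rho}.
\]
Since $\|Z'\|_{\HS}\le\|Z'\|_1\le(1-\rho)^{-1}$, the upper bound follows.

For the lower bound let $\lambda_1\ge\lambda_2\ge\cdots$ be the singular values of $Z'$. Those of $Z$ are $1,0,0,\dots$. By Mirsky's inequality \cite{Mr}, the trace-norm distance between two matrices is at least the $\ell^1$-distance between their sequences of singular values. Since $Z'-Z=\rho\Psi(Z')$, we get
\[
1-\lambda_1+\sum_{j\ge2}\lambda_j\le\|Z'-Z\|_1\le\rho\lambda_1+\rho\sum_{j\ge2}\lambda_j .
\]
Thus $\|Z'\|_{\HS}\ge\lambda_1\ge(1+\rho)^{-1}$, which proves the lower bound.

On functions of $s_1$, the operator $T_\rho$ has the continuous kernel $\sum_k\rho^kU_k(\xi)U_k(\xi')$ with respect to $\sigma$. Its values at $(2,\pm2)$ are
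\[
\sum_k(k+1)^2(\pm\rho)^k=\frac{1\pm\rho}{(1\mp\rho)^3}.
\]
So the two bounds are approached as $\delta\to0$ by $x=q_\delta/\delta$, with $y=x$ and $y=(1-q_{1-\delta})/\delta$ respectively. \qed

\section{Matrix Coefficients and the Exact Borell Inequality}
\label{sec8}

\noindent
{\bf 8.1. Remark.} The results of Sections~\ref{sec4} and~\ref{sec6} fail if $M$ is replaced by $M_2({\mathbb C})\otimes M$, even for elements whose partial trace over $M$ is scalar. Choose $\lambda>0$ such that $w=e^{i\lambda s_1}$ has trace $0$, and consider the projection
\[
p=\frac12\begin{pmatrix}1&w\\ w^*&1\end{pmatrix}.
\]
It satisfies $(\mathrm{id}\otimes\tau)(p)=\frac12I_2$. Its free gradient is bounded, yet its spectrum is disconnected. Its noise sensitivity is at most $t\,\cE(w)/4$, with no logarithm. So no argument which is insensitive to matrix coefficients can prove Theorems~4.2 and~6.4. In our proofs, scalar coefficients enter through the congruence modulo $1$ in 3.2.

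\pt{8.2.} We have not proved the exact inequality
\[
\NS_t(p)\ge\NS_t(q_{\tau(p)})
\]
for all projections $p\in M$ and all $t>0$, and we conjecture that it holds. Theorem~6.4 proves it up to a universal factor. Theorem~6.5 proves it to leading order as $t\to0$, for almost every threshold of a polynomial. By Theorem~7.2, half-spaces also maximize $\tau(pT_\rho p)$ to leading order as $\tau(p)\to0$, among all projections and uniformly in $n$.

\end{document}
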